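\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title{Counting Embedded Minimal Surfaces via Balance Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc Abstract.}
We compute the algebraic number of complete embedded minimal surfaces in $\R^3$ with genus $g$, $k\ge3$ ends and generic prescribed logarithmic growths, in a range of genera that extends past the Hoffman--Meeks bound. The number vanishes exactly when $k>g+2$, which is when the Hoffman--Meeks conjecture predicts that there are no surfaces. Otherwise it is an explicit sum of products of binomial coefficients, and it can be exponentially large. The proof connects the surfaces by a cobordism to balanced configurations of catenoidal necks.

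\section{Introduction}

A complete embedded minimal surface of finite total curvature in $\R^3=\C\times\R$ has finite genus $g$ and a finite number $k$ of ends. After a rotation, the $j$-th end from below is a graph $a_j\log|z|+O(1)$. The \emph{logarithmic growths} $a_j$ are non-decreasing and have sum zero.

The first question about any class of embedded minimal surfaces is which topological types occur. For doubly periodic surfaces with parallel ends, Connor and Weber \cite{CW} answered it by opening the nodes of balanced configurations. For finite total curvature and $k\ge3$, Hoffman and Meeks conjectured that the answer is $k\le g+2$, see \cite{HK}.

In genus zero there are only the plane and the catenoid, by L\'opez and Ros \cite{LR}. Costa, Hoffman and Meeks found three-ended examples of every positive genus \cite{HK}. Meeks, P\'erez and Ros \cite{MPR} bounded $k$ by a non-explicit function of $g$. Weber and Wolf \cite{WW} constructed surfaces with $k=g+2$ for odd $g$, without a proof of embeddedness.

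Traizet \cite{Tr1} obtained embedded examples with any number of ends from balanced configurations. Their genus is necessarily quadratic in $k$ (compare Lemma \ref{ineq}), so opening nodes does not produce surfaces near the conjectured bound. We will show that balance equations nevertheless determine how many such surfaces there are, when they are counted with signs.

Let
\[
\cA=\{a\in\R^k: a_1<\dots<a_k,\ \textstyle\sum a_j=0\}.
\]
Let $\cM_g(a)$ be the space of connected, complete, embedded minimal surfaces of genus $g$ with growths $a$, up to translations and rotations about vertical lines. If this space is compact, it has an \emph{algebraic number} $\#\cM_g(a)\in\mathbb Q$. When all its members are non-degenerate,
\begin{equation}\label{count}
\#\cM_g(a)=\sum_{M\in\cM_g(a)}\frac{(-1)^{\operatorname{index}M}}{|\operatorname{Rot}M|},
\end{equation}
where $\operatorname{Rot}M$ is the group of rotations about vertical lines that preserve $M$. Put $N=k-1$ and
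\begin{equation}\label{beta}
\beta(n)=\frac1{n_N(n_N-1)}\prod_{l=1}^{N-1}\binom{n_l+n_{l+1}-2}{n_l},\qquad
b_{g,k}=\sum_{\substack{n_1\ge1,\ n_2,\dots,n_N\ge2\\ n_1+\dots+n_N=g+k-1}}\beta(n).
\end{equation}

\begin{theorem}\label{main}
There is a constant $c>0$ with the following property. Let $k\ge3$ and
\[
0\le g\le\min\{(1+c)k-1,\ \tfrac12(k-1)(k-2)\}.
\]
For every $a\in\cA$ outside an algebraic hypersurface, $\cM_g(a)$ is compact and
\[
\#\cM_g(a)=-b_{g,k}.
\]
In particular, the algebraic number is zero if and only if $k>g+2$.
\end{theorem}

The last statement holds because all terms of $b_{g,k}$ are positive, and the sum is empty exactly when $g+k-1<2N-1$. So the Hoffman--Meeks bound is the threshold at which a degree becomes non-zero. The conjecture itself remains open: for $k>g+2$ the theorem does not exclude surfaces whose contributions cancel. For $k\le g+2$ it produces embedded surfaces with almost any growths, with no symmetry imposed. For $g$ close to $(1+c)k$ their algebraic number is exponentially large.

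The idea is to replace the top end by a horizontal circle of radius $\rho$. For small $\rho$ there are no solutions, so the total count is zero for every $\rho$. As $\rho\to\infty$, some solutions converge to complete surfaces and others split into catenoids placed at a balanced configuration. The two counts must cancel. Solutions could also split into more complicated pieces, about which little is known. We remove these by a perturbation that exerts a torque on every piece that is not rotationally symmetric.

Degree theory for minimal surfaces goes back to Tomi and Tromba \cite{TT} and White \cite{Wh2}. Hoffman and White \cite{HW} used it to construct complete surfaces. Our description of limits follows the ideas of Ros \cite{Ros} and Traizet \cite{Tr2}, and our forces are those of \cite{Tr1} with image charges added. Counting critical points of logarithmic potentials by an Euler characteristic is familiar from hyperplane arrangements \cite{OT2}.

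Section 2 contains the precise statement, and section 3 the finite-dimensional computations. The perturbation is defined in section 4. Limits of solutions are described in section 5 and counted in section 6. Section 7 completes the proof.

\section{Results}

From now on $k\ge3$, $N=k-1$, and
\[
d:=g+k-1\le \tfrac12k(k-1).
\]
The space between the sheets $l$ and $l+1$ of a surface is called \emph{level} $l$. Put $\alpha_l=e_{l+1}-e_l\in\R^k$. Every $a\in\cA$ can be written as
\[
a=\sum_{l=1}^N f_l\alpha_l,\qquad f_l=-(a_1+\dots+a_l)>0 .
\]
Geometrically, $2\pi f_l$ is the vertical flux across level $l$.

\subsection{The surfaces and their algebraic number}

A \emph{candidate} for $(a,\infty)$ is a connected, properly embedded $C^{2,1/2}$ surface of genus $g$ with $k$ ends. We require the $j$-th end to be the graph of $a_j\log|z|+v_j(1/z)$, with $v_j$ of class $C^{2,1/2}$ near $0$. Let $G$ be the group generated by translations and by rotations about vertical lines.

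If $a_{k-1}<0$ and $\rho<\infty$, a candidate for $(a,\rho)$ is an orientable surface of the same kind, except that its top end is replaced by the boundary circle $\Gamma=\{|z|=\rho,\ x_3=0\}$. In this case $G$ is the group of rotations about the $x_3$-axis.

Let $\nu=(\nu_h,\nu_3)$ be the unit normal, and normalize the mean curvature $H$ so that the first variation is $\int Hv$. This 1-form annihilates the generators of $G$, so it descends to the space of candidates modulo $G$. Its linearization is the Jacobi operator on the conformal compactification \cite{PR}, with Dirichlet condition on $\Gamma$. This operator is Fredholm of index zero, and it is oriented by adding a large positive constant. A minimal surface is \emph{non-degenerate} if the kernel comes from $G$.

A compact, relatively open set of zeroes with finite isotropy therefore has a rational Euler number, obtained by finite-dimensional reduction \cite{CMS,Wh2}. This is what we call its algebraic number. It is additive, and it is invariant under homotopies whose zero set is compact. At transverse zeroes it is the sum of the signs divided by the orders of the isotropy groups, which gives \eqref{count}. The same applies after equivariant perturbations of lower order.

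\subsection{Forces and balance equations}

A \emph{type} is a sequence $n=(n_1,\dots,n_N)$ of positive integers with sum $d$. Take $d$ points $q_i\in\C$, of which $n_l$ are assigned to level $l$. A point of level $l$ has size $\tau_l=f_l/n_l$ and charge $x_i=\tau_l\alpha_l$. Put $c_{ii'}=\ip{x_i}{x_{i'}}$. Two points are \emph{related} if $c_{ii'}\ne0$, that is, if their levels are equal or adjacent. Points of level $N$ are \emph{top points}.

Let $X_n$ be the space of configurations in which related points are distinct and the top points lie in the open unit disk. Define
\[
E=\sum_{i<i'}c_{ii'}\log|q_i-q_{i'}|+B,\qquad
B=-\frac{\tau_N^2}2\sum_{i,i'\text{ top}}\log|1-q_i\bar q_{i'}|.
\]

\begin{definition}
The force on $q_i$ is $F_i=2\,\partial E/\partial q_i$. A configuration is balanced if all forces vanish.
\end{definition}

We call $a$ \emph{generic} if, for every type, the sum of the $c_{ii'}$ over any non-empty set of related pairs is non-zero. Each such sum is a non-zero polynomial in the $f_l$, so generic vectors are dense.

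The next definition lists the relations that hold when complete surfaces break into pieces. The number $t_{ii'}$ measures the distance between two pieces on a logarithmic scale.

\begin{definition}\label{res}
The vector $a\in\cA$ is resonant if there are finitely many pieces $i$, each with a non-empty interval $I_i$ of levels and a vector $x_i$, and a non-zero pseudo-ultrametric $t$ on the set of pieces, such that:
\begin{enumerate}
\item[(R1)] $x_i$ is a combination with positive coefficients of the $\alpha_l$, $l\in I_i$. Moreover $\sum x_i=a$ and $\sum|I_i|+\#\{i:|I_i|\ge2\}\le d$.
\item[(R2)] For each $v\ge0$, the sum of $\ip{x_i}{x_{i'}}$ over the pairs $i\ne i'$ with $t_{ii'}=v$ is zero.
\item[(R3)] For each $l$, the number $\omega_l=\sum_{i'}t_{ii'}\ip{x_{i'}}{\alpha_l}$ is the same for all $i$ with $l\in I_i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{precise}
Let $g\le\frac12(k-1)(k-2)$. If $a\in\cA$ is not resonant, then $\cM_g(a)$ is compact and $\#\cM_g(a)=-b_{g,k}$.
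\end{theorem}

Theorem \ref{main} is the combination of Theorem \ref{precise} with Proposition \ref{nonres}.

\section{Balanced configurations and examples}

\subsection{Counting balanced configurations}

\begin{lemma}\label{ineq}
If $a\in\cA$ is a sum of $m\le d$ vectors $x_i$, each a positive multiple of some $\alpha_l$, then $\sum|x_i|^2>|a|^2$.
\end{lemma}

\begin{proof}
Consider the linear function $\ell(a)=\sum f_l$. Let $v_j$ have its first $j$ entries equal to $j-k$ and the others equal to $j$. Then $2\ell(v_j)=|v_j|^2=kj(k-j)\ge k(k-1)$. As $a$ is a positive combination of all of $v_1,\dots,v_N$, the strict triangle inequality gives $2\ell(a)>\sqrt{k(k-1)}\,|a|$. By Cauchy--Schwarz, $\sum|x_i|^2\ge2\ell(a)^2/m>|a|^2$.
\end{proof}

\begin{proposition}\label{euler}
Let $a$ be generic. If $n_N=1$, there are no balanced configurations of type $n$. If $n_N\ge2$, they form a compact set. Its algebraic number, modulo rotations and relabeling within levels, is $(-1)^d\beta(n)$.
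\end{proposition}

\begin{proof}
By Lemma \ref{ineq}, $c_*=\sum_{i<i'}c_{ii'}$ is negative. The equation $\sum q_iF_i=0$ reads
\begin{equation}\label{vir0}
c_*+\tau_N^2\sum_{i,i'\text{ top}}\frac{q_i\bar q_{i'}}{1-q_i\bar q_{i'}}=0 .
\end{equation}
If $n_N=1$, then $\sum F_i=0$ puts the top point at $0$, which contradicts \eqref{vir0}.

Let $n_N\ge2$. We deform $dE$ through the 1-forms
\[
\operatorname{Re}\sum c_{ii'}\,d\log(q_i-q_{i'})+dB+\tfrac\epsilon2\,d|q|^2 ,
\]
with complex coefficients on the related pairs whose sum remains $c_*$. As $c_*$ is real, these forms descend to $X_n/S^1$. The deformation has three steps.
\begin{enumerate}
\item With $\epsilon=0$, move the coefficients slightly so that all non-empty proper partial sums become non-real.
\item Increase $\epsilon$ to $1$.
\item Move the coefficients to negative real values, keeping all partial sums non-zero. This is possible because we only have to avoid complex hyperplanes.
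\end{enumerate}

We claim that the zeroes stay in a compact set. Equation \eqref{vir0} acquires the term $\epsilon|q|^2$, and each fraction in it has real part at least $-1/2$. So the top points stay away from the unit circle, and $\epsilon|q|^2$ is bounded. In particular no point escapes to infinity in step 3.

Suppose that some points escape in step 1 or 2. Summing $q_iF_i$ over them shows that a non-empty proper partial sum, plus $\epsilon\sum|q_i|^2$, tends to zero. This is impossible in both steps. Finally, suppose that related points collide at $q_*$. Summing $(q_i-q_*)F_i$ over all points that tend to $q_*$ shows that a partial sum vanishes. This proves the claim.

The final form is the differential of a proper function that is bounded below. Its algebraic number is therefore $\chi(X_n/S^1)$. By scaling, $X_n/S^1$ is homotopy equivalent to the projectivized complement of the hyperplanes $q_i=q_{i'}$ of the related pairs. The Euler characteristic of this complement is $P'(1)$, where $P$ is the chromatic polynomial of the graph of related pairs \cite{OT1}. Coloring the levels from the top down gives
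\[
\frac{P(y)}{\prod n_l!}=\binom y{n_N}\prod_{l<N}\binom{y-n_{l+1}}{n_l}.
\]
The first factor vanishes at $y=1$, and the derivative of the product there is $(-1)^d\beta(n)$.
\end{proof}

Note that $\beta(n)=0$ if one of $n_2,\dots,n_{N-1}$ equals $1$. Thus only the lowest level can carry a single neck, and this is the source of the bound $k\le g+2$.

\subsection{Non-resonant growths}

\begin{proposition}\label{nonres}
There is $c>0$ such that, for $g\le(1+c)k-1$, the resonant vectors lie in an algebraic hypersurface.
\end{proposition}

\begin{proof}
The resonant set is semialgebraic, so it suffices to show that it has no interior. Suppose it has. On a smaller open set we can choose the data of Definition \ref{res} smoothly in $a$, with fixed intervals and a fixed pattern of equalities among the $t_{ii'}$. By (R2), $\sum t_{ii'}\ip{x_i}{x_{i'}}$ vanishes identically, and the terms containing $dt$ cancel in its differential. What remains is $2\sum\omega_l\,df_l=0$. Hence
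\begin{equation}\label{kernel}
\sum_{i'}t_{ii'}\ip{x_{i'}}{\alpha_l}=0\qquad(l\in I_i).
\end{equation}

Say that $i$ \emph{covers} the levels in $I_i$. Call it \emph{short} if $|I_i|=1$ and \emph{long} otherwise. Suppose that all pieces covering $l$ lie in one class of the relation $t=0$. Every term of \eqref{kernel} is then non-positive, so no piece outside this class covers $l\pm1$. By induction there is only one class, which is false. So every level is covered by two pieces at positive distance.

By (R1), $e:=d-2N=g-k+1$ is now non-negative, and there are at most $e$ long pieces. If $e=0$, all pieces are short, and Lemma \ref{ineq} contradicts the identity $\sum|x_i|^2=|a|^2$ that follows from (R2). This settles the case $g\le k-1$.

For general $e$, put $b=e+k^{2/3}$. Call a level \emph{exceptional} if it is $1$ or $N$, if it is covered at least three times, if it is an endpoint of a long piece, or if it is covered by just two short pieces. At a level of the last kind, the two pieces contribute at least $f_l^2$ to $\sum|x_i|^2=|a|^2\le2(\max f)^2$. By concavity, $f_l\ge\min(l,k-l)\max f/k$. So there are $O(k^{2/3})$ such levels, and $O(b)$ exceptional levels in all.

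Call $l$ \emph{plain} if none of $l-1,l,l+1$ is exceptional. If two long pieces covered a plain level, \eqref{kernel} would give $\ip a{\alpha_l}=0$. So $l-1,l,l+1$ are covered by one long piece $x$ and by one short piece each. Write the short piece of level $l$ as $\tau_l\alpha_l$. Let $\sigma_l>0$ be its distance from the long piece, and $u_l$ its distance from the next short piece. Then \eqref{kernel} says
\begin{equation}\label{plain}
2\sigma_l\tau_l=\sigma_{l-1}\tau_{l-1}+\sigma_{l+1}\tau_{l+1},\qquad
\sigma_l\ip x{\alpha_l}=u_{l-1}\tau_{l-1}+u_l\tau_{l+1}.
\end{equation}
On each run of plain levels, the numbers $\ip a{\alpha_l}$ are therefore determined by the $\sigma$'s, the $u$'s and two constants. These numbers are independent coordinates on our open set. So the $\sigma$'s and $u$'s take at least $N-O(b)$ distinct values.

By (R2), each value $u_l$ is also the distance of a pair with positive inner product. Such a pair covers a common level. Either this level is plain, and the value is one of the $\sigma$'s, or both pieces are among the $O(b)$ pieces that are not short pieces of plain levels. An ultrametric on $O(b)$ points takes $O(b)$ values. Thus the $\sigma$'s alone take $N-O(b)$ values.

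It follows that $u_l=\max(\sigma_l,\sigma_{l+1})$ with $O(b)$ exceptions. With $O(b)$ further exceptions, the only non-orthogonal pairs at distance $\sigma_l$ consist of the short piece $l$ together with the long piece, or with a neighbor whose $\sigma$ is smaller. For such $l$, (R2) says that $\ip x{\alpha_l}$ is the sum of the $\tau_{l\pm1}$ over these neighbors. But \eqref{plain} gives $\ip x{\alpha_l}\ge\tau_{l-1}+\tau_{l+1}$. So $\sigma$ has a strict local maximum at all but $O(b)$ levels, which forces $N=O(e+k^{2/3})$.

This is false if $e\le ck$ with $c$ small and $k\ge k_0$. Taking also $c<1/k_0$ reduces the remaining $k$ to the case $e\le0$.
\end{proof}

\subsection{Examples}

For $g=k-2$ the only term of \eqref{beta} is $n=(1,2,\dots,2)$, so the algebraic number is $-1/2$ for every $k$. For $k=3$ this agrees with Costa's surface, which has index $5$ and a vertical axis of order two \cite{HK}. For $g=0$ the theorem agrees with \cite{LR}.

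For $g=k-1$ and $k\ge4$, adding one neck to each level in turn gives $b_{g,k}=(3k-8)/2$. In general, the types with $n_1=1$, $n_N=2$ and all other entries equal to $2$ or $3$ give
\[
b_{g,k}\ge\frac12\binom{k-3}{g-k+2}.
\]
This is exponentially large for $g=\lfloor(1+c)k\rfloor-1$.

\section{The perturbed equation}

Let $\chi$ be a smooth function of $\nu_3^2$, with values in $[0,1]$, that is positive exactly where $|\nu_h|>1/2$. We call this set the \emph{steep part} of a candidate $M$, and we put $d\mu=\chi\,dA$. To a point $p=(z,x_3)\in M$ attach the row vector
\[
w(p)=(\nu,\ z\cdot\nu_h,\ iz\cdot\nu_h)\in\R^5 .
\]
Its entries are the resultant, the horizontal virial and the vertical torque of a unit normal force at $p$.

For five points $p_1,\dots,p_5$, let $\Delta=\det(w(p_i))$. Let $C_i$ be the cofactor of the last entry of row $i$, and let $D^2=1+\sum_{i<i'}|p_i-p_{i'}|^2$. These quantities are invariant under translations and rotations about vertical lines, and
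\[
\sum_iC_i\,w(p_i)=(0,0,0,0,\Delta).
\]
Define
\[
\lambda=\frac{\int\Delta^2D^{-4}\,d\mu^5}{\int\Delta^2D^{-3}\,d\mu^5}\in(0,1],\qquad \theta=D^{-4}-\lambda D^{-3},
\]
\[
P_M(p_1)=\frac{\chi(p_1)}{(1+\mu(M))^5}\int C_1\Delta\,\theta\,d\mu(p_2)\cdots d\mu(p_5).
\]
If $\Delta$ vanishes on the steep part, put $P_M=0$. For $s\in[0,1]$, a \emph{solution} is a candidate with
\begin{equation}\label{eq}
H=sP_M .
\end{equation}

The perturbation has three properties.
\begin{enumerate}
\item[(P1)] It is a superposition, over 5-tuples, of the normal forces $C_i\Delta\theta$ at the points $p_i$. The forces of one tuple have zero resultant, zero virial, and torque $\Delta^2\theta$. The total torque vanishes by the choice of $\lambda$, so \eqref{eq} descends modulo $G$.
\item[(P2)] If a tuple has horizontal diameter $\ell$, then $C_i=O(\ell)$ and $\Delta=O(\ell^2)$. So its forces are $O(D^{-1}+\lambda)$, and solutions satisfy $\sup|H|+\int|H|\le Cs$ with an absolute constant $C$.
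\item[(P3)] We have $P_M=\chi\ip{V_M}\nu$, where $V_M$ is a vector field on $\R^3$ with uniformly bounded derivatives. So the strong maximum principle holds between any two sheets of a solution. It also holds between a solution and a horizontal plane.
\end{enumerate}
In particular, a solution with $\rho<\infty$ lies in $\{x_3\le0\}$. Its vertical flux through $\Gamma$ is $2\pi a_k$, so that
\begin{equation}\label{small}
\rho\ge a_k .
\end{equation}

\begin{lemma}\label{rot}
Let $\Sigma$ be a connected non-flat minimal surface with an end $u=x\log|z|+\mathrm{const}+o(1)$. If $\Delta$ vanishes on an open subset of $\Sigma$, then $\Sigma$ is part of a vertical catenoid.
\end{lemma}

\begin{proof}
The components of $w$ satisfy a linear relation, which holds on the end by analyticity. It reads $(v+(b+ic)z)\cdot\nabla u=v_3$. If $b=c=0$, the end is invariant under a translation, hence flat. Otherwise we may assume $v=0$. If $b\ne0$, following the flow to infinity gives $u=x\log|z|+\mathrm{const}$, which is minimal only for $x=0$. So $b=0$ and $u$ is rotationally symmetric.
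\end{proof}

A solution is connected and has at least two ends, so it is not a graph and its steep part is non-empty. By Lemma \ref{rot}, $\Delta$ does not vanish there. Hence $P_M$ depends smoothly on $M$ near the solutions, and solutions have finite isotropy.

\section{Limits of solutions}

In this section $M$ runs through a sequence of solutions whose growths converge to $a\in\cA$. Either $\rho=\infty$ throughout, or $\rho$ is finite and $a_{k-1}<0$. We assume $s\le s_0$, with $s_0$ so small that $\int|H|\le\pi\min f_l$. We suppress the index and pass to subsequences freely. Constants may depend on the sequence.

\subsection{Cores and sheets}

By Gauss--Bonnet and (P2), $\int|A|^2$ is bounded. The monotonicity formula bounds the area ratios, because its boundary term is at most the length of a radial projection of $\Gamma$. By the usual compactness argument \cite{Wh1,Ros}, any translates of $M$ converge with finite multiplicity, smoothly away from a finite set. The limit solves an equation of the form (P3). Its interior singularities are removable, and its sheets are disjoint away from $\Gamma$.

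A sheet of the limit that passes through $\Gamma$ without ending there is the plane $x_3=0$. This can happen only if the sheet bounded by $\Gamma$ is flat too, since otherwise the two would cross in $M$. Where the multiplicity is one, the convergence is smooth by Allard's theorems.

Testing the equation for $x_3$ with a bounded function of $x_3$ gives
\begin{equation}\label{slab}
\int_{M\cap\{y<x_3<y+h\}}|\nu_h|^2\le Ch\qquad\text{for all }y\text{ and }h>0.
\end{equation}
So no limit contains a tilted plane or half-plane. Consequently, a definite amount of $\int|A|^2$ lies within bounded distance of every point with $|\nu_h|\ge1/10$.

These points are therefore covered by finitely many balls of a fixed radius $L$ whose centers diverge from each other. We call the balls \emph{cores}. Each core contains such a point, with one possible exception: if $\rho$ is bounded, we require one core to contain $\Gamma$. This is the \emph{boundary core}. Let $p_i\in\C$ be the horizontal position of the $i$-th core, and $M^i$ the limit of $M$ as seen from it. The ends of $M^i$ are minimal graphs, and they are horizontal by \eqref{slab}. We take $L$ so large that $M$ meets the boundary of each core in nearly equatorial circles or half-circles.

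Fill in these curves by disjoint graphs. Each component of $M$ outside the cores then covers the plane, the disk $|z|\le\rho$, or its exterior, with $\Gamma$ covered once. So it is a graph. We call these graphs \emph{sheets} and number them $u_1<u_2<\cdots$, with filled-in domains $\Omega_j$. Each core meets a set of consecutive sheets, and it \emph{covers} the levels between them. There are four cases.
\begin{enumerate}
\item[I.] $\rho=\infty$. There are $k$ sheets over $\C$.
\item[II.] $\rho\to\infty$. There are $k$ sheets, and the top one lies over the disk.
\item[III.] $\rho\to\infty$. There are $k-1$ sheets, and the top one lies over the exterior of the disk.
\item[IV.] $\rho$ is bounded. There are $k-1$ sheets over $\C$.
\end{enumerate}
Let $x_{ij}$ be the growth of the end of $M^i$ in sheet $j$. Put $x_{ij}=0$ if there is no such end, or if it is asymptotic to a half-plane. This defines the \emph{charge} $x_i\in\R^k$. Let $\delta_j(z)$ be the distance from $z$ to the positions of the cores that meet sheet $j$. For the exterior sheet in case III, include the origin among these positions.

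\begin{lemma}\label{grad}
We have $|\nabla u_j|\le C/\delta_j$. For any centers $z_0$ and scales $r\to\infty$, the functions $u_j(z_0+rz)$ converge, up to constants, to a harmonic function with finitely many logarithmic poles. It is constant on the boundary of its domain, and its gradient decays at infinity. If $\Omega_j=\C$ and $|z-z'|\to\infty$, then
\begin{equation}\label{height}
u_j(z)-u_j(z')=\sum_ix_{ij}\log\frac{1+|z-p_i|}{1+|z'-p_i|}+o(\log|z-z'|).
\end{equation}
This also holds for the top sheet in case II, provided that the cores with $x_{ik}\neq0$ stay at distance $\gtrsim\rho$ from $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda=\sup\delta_j|\nabla u_j|\to\infty$. Near an almost maximal point, rescale the domain by $\delta_j$ and divide $u_j$ by $\Lambda$. By interior and boundary gradient estimates, the result has bounded oscillation and Dirichlet integral bounded below. But \eqref{slab} bounds this integral by $C/\Lambda$, a contradiction.

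The limits are therefore harmonic with at most logarithmic singularities. Singularities on the boundary are removable by reflection. By conservation of flux, a pole to which cores converge has as coefficient the sum of their $x_{ij}$.

So the two sides of \eqref{height} have gradients that differ by $O(1/\delta_j)$, and by $o(1/\delta_j)$ when $\delta_j\to\infty$ (on the disk, as long as $\delta_j=o(\rho)$). Integrate along a path with $\int|dz|/\delta_j=O(\log|z-z'|)$.
\end{proof}

\subsection{Balancing}

On a sheet, the tensor
\[
T=\big(\sqrt{1+|\nabla u|^2}-1\big)I-\frac{\nabla u\otimes\nabla u}{\sqrt{1+|\nabla u|^2}}
\]
is divergence free and has trace $O(|\nabla u|^4)$. Let $\xi$ denote outer normals in the plane. In cases II and III, let $\vartheta$ be the angle along $\Gamma$ between $\xi$ and the conormal of $M$.

Let $Y$ be a horizontal translation, rotation or dilation field. Let $Z$ be a disk whose boundary avoids the cores, and $M_Z$ the part of $M$ over $Z$. The first variation formula is
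\begin{multline}\label{first}
\int_{M_Z}\dv_MY-\sum_j\int_{\Omega_j\cap Z}\dv Y-\int_{M_Z}H\ip Y\nu\\
=\sum_j\int_{\Omega_j\cap\partial Z}T_j(Y,\xi)-\int_{\Gamma\cap Z}(1-\cos\vartheta)\,Y\cdot\xi .
\end{multline}
In case IV the last term is replaced by the conormal integral over $\Gamma$. This vanishes for $Y=iz$, and for $Y=z$ we count it as part of the boundary core.

Take $Y=z$. Outside the cores, the first two terms add up to $\int\operatorname{tr}T$. By Lemma \ref{grad}, they therefore converge to a sum $\sum \mathcal E_i$ of finite contributions, one from each core. An end of growth $x$ contributes $-\pi x^2$ to the right side. The term on $\Gamma$ is $-\pi W$ in case II and $\pi W$ in case III, where
\[
W=\frac\rho\pi\int_\Gamma(1-\cos\vartheta)\ \ge\ \frac1{4\pi^2}\Big(\int_\Gamma\sin\vartheta\Big)^2=a_k^2 .
\]
Letting $Z$ exhaust the plane and using (P1), we see that \emph{$W$ is bounded}. We use the same letter for its limit. It follows that arcs of $\Gamma$ of length $o(\rho)$ carry no vertical flux in the limit, and that a sheet of $M^i$ bounded by a line is flat.

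Call a core \emph{thin} if its $\mu$-measure tends to zero, and \emph{thick} otherwise. Let $R$ be one plus the diameter of the set of centers of the thick cores.

\begin{lemma}\label{cores}
\begin{enumerate}
\item[(a)] A thin core other than the boundary core has $x_i=0$ and meets at least two sheets. A thin boundary core meets only the top sheet and has $x_i=-a_ke_{k-1}$.
\item[(b)] Any two consecutive sheets are joined by a thick core.
\item[(c)] $\lambda\le C/R$. The forces exerted by tuples that meet several cores tend to zero.
\item[(d)] For a thick core other than the boundary core, $M^i$ has no boundary. Its charge $x_i$ is non-zero, and is a positive combination of the $\alpha_l$ of the levels it covers.
\item[(e)] In case II, the thick cores on the top sheet stay at distance $\gtrsim\rho$ from $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The limit of a thin core is a union of minimal graphs. Except at the boundary core, these are horizontal planes or half-planes. If there were only one sheet, the convergence would be smooth and there would be no point with $|\nu_h|\ge1/10$. At the boundary core, the graph bounded by $\Gamma$ has growth $-a_k$, and a horizontal plane would cross it.

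(b) Otherwise the flux $2\pi f_l$ of the lowest $l$ ends would be balanced by $\int H\nu_3$ alone, contrary to the choice of $s_0$.

(c) The normals of the steep part of a thick $M^i$ span $\R^3$. Otherwise this bounded set would be ruled by parallel segments along which $\nu$ is constant, and these would extend to rays.

If $R\to\infty$, then by (b) two thick cores on a common sheet are at horizontal distance $\ell\sim R$. For three points in one of them and two in the other,
\begin{equation}\label{delta}
|\Delta|=\ell^2\,|\det(\nu^1,\nu^2,\nu^3)\det(\nu_h^4,\nu_h^5)|+O(\ell).
\end{equation}
So $\int\Delta^2D^{-3}\gtrsim R$, while $\int\Delta^2D^{-4}$ is bounded. The second claim follows from (P2), since either $\lambda\to0$ or there is only one thick core.

(d) By (c) and (P1), the growths of $M^i$ have sum zero. They are non-decreasing because the sheets are ordered. If they all vanish, $x_3$ attains its maximum on the compactification of each component without boundary. Then $M^i$ is flat and the core is thin. If $M^i$ has boundary, it lies in a lower half-space, so its growths do all vanish.

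(e) At scale $\rho$, the limit of the top sheet has boundary flux $2\pi a_k$, because flux does not concentrate on short arcs. So its interior poles have total coefficient $a_k=\sum_ix_{ik}$. By (d), every thick core on this sheet has $x_{ik}>0$, so none of them approaches the boundary.
\end{proof}

Call a sequence of disks with centers $z_0$ and radii $r\to\infty$ \emph{clean} if the following hold.
\begin{itemize}
\item Each $|p_i-z_0|/r$ tends to $0$ or $\infty$.
\item Either $r=o(R)$, or the disk contains all cores.
\item Either $\rho\gg r$, or $\Gamma$ is at distance $\gg r$, or $z_0=0$ and $\rho\ll r$.
\end{itemize}
If $R\to\infty$, every set of cores of horizontal diameter $o(R)$ lies in a clean disk with $r=o(R)$.

\begin{lemma}\label{balance}
\begin{enumerate}
\item[(a)] In cases I, II, III and IV respectively, $\sum|x_i|^2-|a|^2$ equals
\[
0,\qquad W-a_k^2,\qquad -W-a_k^2,\qquad -a_k^2 .
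\]
\item[(b)] In cases I and II, let $J$ be the set of cores over a clean disk. If the disk does not contain $\Gamma$, the sum of $\ip{x_i}{x_{i'}}$ over the pairs $i\neq i'$ in $J$ is zero. If it does, the sum over all other pairs is zero.
\item[(c)] Suppose that $R\to\infty$ and $s\not\to0$. Over a clean disk with $r=o(R)$, we have $\int\Delta^2D^{-4}d\mu^5\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{first}, with $Y=z-p_i$, to larger and larger pieces of $M$ around a single core. By (P1) and Lemma \ref{cores}(c), the perturbation contributes nothing in the limit. So $\mathcal E_i=-\pi|x_i|^2$, and this proves (a).

On the boundary of a clean disk, $r\nabla u_j$ converges to a constant multiple of $\xi$, by Lemma \ref{grad}. If $\Gamma$ passes within distance $O(r)$ and $\rho\gg r$, then the multiple is zero on the top sheet because $W$ is bounded. In that case the term on $\Gamma$ in \eqref{first} is $O(rW/\rho)\to0$.

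Tuples that lie only partly over the disk exert forces $O(1/r+\lambda)=O(1/r)$, at distance $o(r)$ from $z_0$. Their virial and torque therefore tend to zero. Now $Y=z-z_0$ gives (b); when the disk contains $\Gamma$, subtract the result from (a).

The field $Y=i(z-z_0)$ gives $s\int\Delta^2\theta\,d\mu^5\to0$, where the integral is over tuples above the disk. On these tuples $\lambda\Delta^2D^{-3}=O(r/R)\to0$. This proves (c).
\end{proof}

\subsection{The two kinds of limits}

Call a sequence \emph{simple of type $n$} if it is in case II and the following hold. There are exactly $d$ cores. Of these, $n_l$ converge smoothly to catenoids with charge $(f_l/n_l)\alpha_l$. The configurations $(p_i/\rho)$ converge in $X_n$.

\begin{proposition}\label{alt}
Suppose that $R$ is bounded or that $s$ is bounded away from zero. After passing to a subsequence, one of the following holds.
\begin{enumerate}
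\item We are in case I or IV, and $M$ converges modulo $G$ to a solution.
\item We are in case II, there is a single core, and its position is $o(\rho)$. As seen from this core, $M$ converges smoothly to a solution with $\rho=\infty$.
\item The sequence is simple.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. If $R\to\infty$, then the thick cores are catenoids, and any two of them on a common sheet are at distance $\gtrsim R$.}

The second claim follows from Lemma \ref{balance}(c) and \eqref{delta}. The same lemma shows that $\Delta=0$ on the steep part of each $M^i$, so $M^i$ is minimal. By Lemma \ref{rot}, a thick $M^i$ contains a vertical catenoid, or at the boundary core a part of one with a single end. Any other component would cross it.

Suppose that the catenoid has multiplicity at least two. With the origin on its axis, the last entry of $w$ vanishes on it. So $V_M$ converges to $f\cdot iz$, for a rotationally invariant function $f$. The normalized distance between two sheets converges to a positive solution of the Jacobi equation, with an additional term proportional to the angular derivative. It extends across its finitely many singular points as a supersolution. Its average over rotations is a positive supersolution of the Jacobi equation. This is impossible because the catenoid is unstable.

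\emph{Step 2. The possible cases.}

Suppose we are in case III, or in case IV with a boundary core that meets only the top sheet. By Lemma \ref{balance}(a), the cores other than the boundary core satisfy
\[
\sum x_i+a_k\alpha_N=a,\qquad \sum|x_i|^2+|a_k\alpha_N|^2\le|a|^2 .
\]
If $R\to\infty$, there are at most $d-1$ catenoids since the genus is $g$. This contradicts Lemma \ref{ineq}. If just one of these cores is thick, the left side of the inequality is $|a|^2+2a_k(a_k+a_{k-1})>|a|^2$, again a contradiction.

So case III does not occur. In case IV, $R$ is bounded and the boundary core is the only thick core. In case I, Lemmas \ref{ineq} and \ref{balance}(a) show in the same way that $R$ is bounded.

\emph{Step 3. There are no thin cores.}

A thin core covers some level $l$, so $u_{l+1}-u_l$ is bounded near it. Let $r\to\infty$ be its distance from the nearest thick core that covers $l$. Apply \eqref{height} between these two cores.

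If there is only one thick core, the gap grows by $(\ip a{\alpha_l}+o(1))\log r$. Otherwise the thick core has a charge $\tau\alpha_l$, and all other thick cores on these two sheets are at distance $\sim R$ from it. The gap then grows by at least
\[
2\tau\log\min(r,R)+\ip a{\alpha_l}\log^+(r/R)-o(\log r).
\]
In both cases the gap tends to infinity, a contradiction.

\emph{Step 4. Conclusion.}

If $R$ is bounded, there is now a single core. The growths of its limit are distinct and every component has an end. So the multiplicity is one and the convergence is smooth. The ends converge by Lemma \ref{grad}. This gives the first alternative in cases I and IV.

In case II, \eqref{first} for translations gives $\int_\Gamma(1-\cos\vartheta)\xi=0$. Suppose that all cores on the top sheet converge to one point $q$ at scale $\rho$. The limit of the top sheet is then $a_k$ times the Green function with pole $q$, and the identity forces $q=0$. Hence $W=a_k^2$. For bounded $R$ this gives the second alternative.

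For $R\to\infty$, the equality $W=a_k^2$ contradicts Lemmas \ref{ineq} and \ref{balance}(a). So two catenoids on the top sheet are at distance $\sim\rho$, and $R\sim\rho$ by Step 1. There are $d$ catenoids because the genus is $g$. At distance $\sim\rho$ from all of them, \eqref{height} gives $u_{l+1}-u_l=(2\tau+o(1))\log\rho$, where $\tau$ is the size of any catenoid of level $l$. So these sizes are equal, and the sequence is simple.
\end{proof}

\begin{proposition}\label{compact}
If $a$ is not resonant and $s_0$ is small, then the solutions with growths $a$, $\rho=\infty$ and $s\in[0,s_0]$ form a compact set modulo $G$.
\end{proposition}

\begin{proof}
Otherwise Proposition \ref{alt} and a diagonal argument give a sequence with $s\to0$ and $R\to\infty$. Take the thick cores as pieces, and put
\[
t_{ii'}=\lim\frac{\log(1+|p_i-p_{i'}|)}{\log R}.
\]
This is a non-zero pseudo-ultrametric.

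Each thick $M^i$ is a non-flat embedded minimal surface. It is connected by the strong half-space theorem, and has multiplicity one because it is unstable. If $|I_i|\ge2$, it has at least three ends, so its genus is positive by \cite{LR}. The graph of sheets and thick cores has first Betti number $\sum|I_i|-N$. Adding this to the genera of the pieces gives at most $g$, which proves (R1).

Lemma \ref{balance}(a), together with Lemma \ref{balance}(b) for disks of radius $R^v$ and almost every $v\in(0,1)$, gives (R2). Finally, $u_{l+1}-u_l$ is bounded near every core that covers $l$, so \eqref{height} gives (R3). Thus $a$ is resonant.
\end{proof}

\section{Counting the solutions for large $\rho$}

Fix a generic $a$ with $a_{k-1}<0$, and fix $s=s_0>0$. For large $\rho$, Proposition \ref{alt} divides the solutions into open and closed subsets. One consists of the solutions with a single core, and there is one more for each type $n$.

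\subsection{Solutions with a single core}

\begin{proposition}\label{one}
For large $\rho$, the solutions with a single core have the same algebraic number as the solutions with $\rho=\infty$.
\end{proposition}

\begin{proof}
The solutions with $\rho=\infty$ form a compact set by Proposition \ref{alt}. In both problems, translate $M$ so that $\mu$ has its barycenter at the origin. The circle $\Gamma$ then has an unknown height and an unknown horizontal center $\rho\zeta$, with $\zeta$ small.

Cut the top sheet along $|z|=L$, for a large fixed $L$. Given boundary values near those of a complete solution, there is a unique minimal graph with $|\nabla u|=O(1/|z|)$ over the region between the two circles that is constant on the outer circle and has flux $2\pi a_k$. This follows by contraction. Indeed, after scaling by $L$ the data are small, the nonlinear term is cubic and $O(|z|^{-4})$, and the linear problem with such a source has a solution with gradient $O(1/|z|)$ uniformly in $\rho$. This graph determines the height of $\Gamma$. The flux increases with that height and the graph is stable, so this elimination does not change signs.

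As $\rho\to\infty$, the graph converges to the end with the same boundary values and growth $a_k$. At scale $\rho$ it converges to a Green function. So equation \eqref{eq}, taken modulo translations, converges to the equation for complete surfaces, which does not involve $\zeta$.

Two equations remain, those for horizontal translations. They say that the force $\int_\Gamma(\cos\vartheta-1)\xi$ vanishes. After multiplication by $\rho$, this force converges to a positive multiple of $\zeta/(1-|\zeta|^2)$. The limit problem is thus the product of the complete problem with an equation that has one zero, of sign $+1$. Homotopy invariance finishes the proof.
\end{proof}

\subsection{Removing the perturbation}

\begin{lemma}\label{K}
The limit configurations of all simple sequences of type $n$, with $s\in[0,s_0]$, lie in a compact subset of $X_n$.
\end{lemma}

\begin{proof}
Otherwise a diagonal sequence has $d$ catenoid cores with the charges of type $n$, while $(p_i/\rho)$ leaves $X_n$. By Lemma \ref{cores}(e), the top points stay away from the unit circle.

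If related points collide, take a clean disk of radius $o(\rho)$ around them. If points escape to infinity, take a clean disk that contains $\Gamma$ and exactly the bounded points. In both cases Lemma \ref{balance}(b) says that a non-empty sum of the $c_{ii'}$ vanishes. But $a$ is generic.
\end{proof}

Choose an invariant compact set $K\subset X_n$ whose interior contains these limits and all balanced configurations. For $q\in K$, let $U_j$ be the harmonic function with poles $x_{ij}\log|z-q_i|$, taken to be zero on the unit circle when $j=k$.

Fix a small $\eta>0$. We say that a surface is \emph{$\eta$-close} to a model made of catenoids and harmonic functions if two conditions hold. It is $\eta$-close in $C^1$ to each catenoid in a ball of radius $1/\eta$. Elsewhere it consists of graphs whose gradients differ from those of the harmonic functions by less than $\eta/\delta_j$. Let $\cU_\rho$ be the set of candidates that are $\eta$-close to the model with catenoids of sizes $\tau_l$ at the points $\rho q_i$ and sheets $U_j(z/\rho)$, for some $q$ in the interior of $K$.

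Every sequence of solutions in the closure of $\cU_\rho$, with $\rho\to\infty$, has a simple subsequence. If $s\not\to0$, this is Proposition \ref{alt}. If $s\to0$, the cores converge to embedded minimal annuli of finite total curvature, hence to catenoids, and their sizes are determined as in Step 4 above. Conversely, a simple sequence eventually lies in $\cU_\rho$, by Lemmas \ref{grad} and \ref{K}.

So for large $\rho$ and all $s\in[0,s_0]$, no solution lies on the boundary of $\cU_\rho$. We may therefore count the solutions of type $n$ at $s=0$, where they are minimal surfaces.

\subsection{Solving the matching problem}

\begin{lemma}\label{neck}
Let $\sigma$ range over a compact subset of $(0,\infty)$, and let $\phi^\pm$ be sufficiently small $C^{2,1/2}$ functions of mean zero on the circle. For large $r$, the two curves over $|z|=r$ with heights $\pm\sigma\log r+\phi^\pm$ bound exactly one minimal annulus that is $\eta$-close to a catenoid of size $\sigma$, centered within $\eta r$ of the axis. This annulus has index one and no nullity.

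As $r\to\infty$, its two sheets converge at scale $r$, up to constants, to
\[
\pm\sigma\log\Big|\frac{z-p}{1-\bar pz}\Big|+\hat\phi^\pm ,
\]
where the hat denotes harmonic extension. If $\phi^+$ and $\phi^-$ have the same first Fourier mode, then $p=0$.
\end{lemma}

\begin{proof}
Consider a sequence of annuli that satisfy the closeness conditions with weak inequalities, and let $r\to\infty$. Its core converges to a catenoid. The size of this catenoid is $\sigma$, by the argument for \eqref{height}. So the limit at scale $r$ has the stated form. The horizontal forces on the two sides of the neck cancel, which gives
\[
\frac{2\sigma p}{1-|p|^2}+\nabla(\hat\phi^+-\hat\phi^-)(p)=0 .
\]
This equation has a unique small solution $p=O(\|\phi\|)$, and it is zero if the first modes agree. For $\|\phi\|\ll\eta$ and large $r$, the closeness inequalities are therefore strict.

The Gauss map omits the poles and maps the boundary curves to small embedded loops around them. So it is a diffeomorphism onto a proper subdomain of the sphere that contains a wide equatorial band. By domain monotonicity, the Dirichlet eigenvalues of this domain satisfy $\lambda_1<2<\lambda_2$. This gives the index and nullity.

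The annuli therefore form a covering of the convex set of boundary data. For $\phi=0$, non-degeneracy forces rotational symmetry, so there is exactly one annulus. Hence the covering has one sheet.
\end{proof}

\begin{proposition}\label{glue}
For large $\rho$, the algebraic number of minimal surfaces in $\cU_\rho$ is $(-1)^d$ times the algebraic number of balanced configurations of type $n$.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$. For a neck $i$ of level $l$, consider two curves over the circle $|z-\rho q_i|=\epsilon\rho$, with heights
\[
h_l\log\rho+\phi_i^-\qquad\text{and}\qquad h_{l+1}\log\rho+\phi_i^+ .
\]
The unknowns $(q,h,\phi)$ are subject to the following conditions.
\begin{itemize}
\item $q\in K$, $h_k=0$, and $h_{l+1}-h_l$ is near $2\tau_l$.
\item The $\phi_i^\pm$ are bounded and have small non-constant part. On each sheet $j<k$ their means have sum zero.
\item $\phi_i^+$ and $\phi_i^-$ have the same first Fourier mode.
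\end{itemize}
Span each pair of curves by the annulus of Lemma \ref{neck}. Extend each sheet outside the circles by a minimal graph with growth $a_j$, or with boundary $\Gamma$ if $j=k$. These graphs exist by the implicit function theorem, since at scale $\rho$ their equation is $\Delta u=O(\rho^{-2})$. We obtain a piecewise minimal surface. Its first variation defines a 1-form $\Theta_\rho$ in the variables $(q,h,\phi)$.

\emph{Zeroes and signs.} On a given surface, moving the center $q_i$ by $\dot q$ changes the first mode of $\phi_i^+-\phi_i^-$ by $2\tau_l\,\dot q\cdot\xi/\epsilon$, up to a small relative error. So each minimal surface in $\cU_\rho$ arises from a unique $(q,h,\phi)$, up to relabeling. For the same reason, the variations of $(q,h,\phi)$ correspond bijectively to the normal variations along the curves. Hence $\Theta_\rho$ vanishes exactly when the surface has no creases. Such a surface is embedded, since consecutive sheets are about $2\tau_l\log\rho$ apart.

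Consider the variations that vanish on the curves. The graphs are strictly stable, so by Lemma \ref{neck} the second variation is non-degenerate of index $d$ on this space. Its orthogonal complement consists of the piecewise Jacobi fields, and there the second variation is the derivative of $\Theta_\rho$. So passing to $\Theta_\rho$ multiplies all signs by $(-1)^d$. This remains true after a small perturbation, supported away from the curves, that makes the zeroes transverse.

\emph{The limit $\rho\to\infty$.} Divide the $h$-components of $\Theta_\rho$ by $\log\rho$. By Lemma \ref{neck}, the resulting equations converge as $\rho\to\infty$.

To see that the degree passes to the limit, note that the crease along a curve is determined by $\phi$ and by the traces on the circles of radii $\epsilon/2$ and $2\epsilon$. It is obtained from two Dirichlet problems on fixed annuli, and its derivative with respect to $\phi$ is invertible. Solving for $\phi$ turns the equations into a compact perturbation of the identity that is continuous up to $\rho=\infty$.

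The limit equations are triangular. The $h$-components are the first $k-1$ entries of
\[
\pi\sum_ln_l(h_{l+1}-h_l)\alpha_l-2\pi a .
\]
This is the gradient of a strictly convex quadratic function, with minimum at $h_{l+1}-h_l=2\tau_l$.

For this $h$, the $\phi$-component is the differential of a Dirichlet energy, which is again strictly convex. Without the condition on first modes, its minimum would be given by the $U_j$. These violate the condition by $O(\epsilon)$. So outside the circles, the constrained minimum differs from $U_j$ by the fields of dipoles of strength $O(\epsilon^2)$ at the $q_i$. Eliminating $h$ and $\phi$ does not change signs.

It remains to compute the $q_i$-component. The horizontal forces of an annulus on its two boundary curves cancel. So this component is $-\int T\xi$, summed over the two outer sheets. It equals $2\pi\nabla_{q_i}E+O(\epsilon)$. For small $\epsilon$ it has the same algebraic number on $K$ as $dE$.
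\end{proof}

\section{Proof of Theorem \ref{precise}}

Let $a$ be non-resonant. Join it by a segment in $\cA$ to a generic vector $a'$ with $a'_{k-1}<0$. Choose $s_0>0$ small enough for section 5 along this segment, and for Proposition \ref{compact} at $a$.

By Proposition \ref{compact}, $\cM_g(a)$ is compact, and $\#\cM_g(a)$ is also the algebraic number of complete solutions with growths $a$ and $s=s_0$. By Proposition \ref{alt}, the complete solutions with $s=s_0$ form a compact set over the whole segment. So the algebraic number at $a'$ is the same.

Now keep $a'$ and $s_0$ fixed, and let $\rho$ be finite. By Proposition \ref{alt}, the solutions with $\rho$ in a bounded interval form a compact set. By \eqref{small}, there are none for small $\rho$. So their algebraic number is zero for every $\rho$.

For large $\rho$, the solutions with a single core contribute $\#\cM_g(a)$, by Proposition \ref{one}. By Propositions \ref{euler} and \ref{glue}, the solutions of type $n$ contribute $\beta(n)$ if $n_N\ge2$, and nothing if $n_N=1$. Therefore
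\[
0=\#\cM_g(a)+\sum_{n_N\ge2}\beta(n)=\#\cM_g(a)+b_{g,k}.\qquad\Box
\]

\end{document}
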